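\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vep}{\varepsilon}

\begin{document}
\title[The modulus of continuity of Lyapunov exponents]
{The modulus of continuity of Lyapunov exponents\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

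\begin{abstract}
At every compactly supported distribution on $\GL(d)$, a perturbation of size
$\delta$ changes the Lyapunov exponents by at most $C/\log(1/\delta)$. This
modulus is optimal. The same estimate holds over Gibbs measures for locally
constant cocycles, and for sufficiently bunched H\"older cocycles. The usual
fiber bunching condition, which implies continuity in dimension $2$, does not
imply it in dimension $4$ or higher.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $d\ge2$, matrices $A_1,\dots,A_l\in\GL(d,\R)$ and positive weights
$p_1,\dots,p_l$ with sum one. Choose $g_1,g_2,\dots$ independently, taking $A_i$
with probability $p_i$. By Furstenberg and Kesten~\cite{FKe}, the singular values
$\sigma_1\ge\dots\ge\sigma_d$ of the product have almost sure growth rates
\[
\lambda_k=\lim_{n\to\infty}\frac1n\log\sigma_k(g_n\cdots g_1).
\]
Bocker and Viana~\cite{BV} proved that for $d=2$ these \emph{Lyapunov exponents}
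are continuous functions of the matrices and the weights. Avila, Eskin and
Viana~\cite{AEV} removed the restriction on $d$. We find the best modulus of
continuity that is valid at all points.

\begin{maintheorem}\label{t.finite}
For every $(A_1,\dots,A_l,p_1,\dots,p_l)$ there is $C>0$ such that, for small
$\delta$, moving the matrices and weights by at most $\delta$ changes each
$\lambda_k$ by at most $C/\log(1/\delta)$. In every dimension $d\ge2$ there are
data for which this cannot be improved to $o(1/\log(1/\delta))$.
\end{maintheorem}

The support need not be finite. For compactly supported probability measures on
$\GL(d,\R)$, let $W_1$ be the Wasserstein distance for the operator norm, and put
\[
\dist(\nu,\nu')=W_1(\nu,\nu')+\max_{g\in\supp\nu'}\dist(g,\supp\nu).
\]
Write $L_k=\lambda_1+\dots+\lambda_k$ and $L_0=0$.

\begin{maintheorem}\label{t.compact}
For every compactly supported $\nu$ there are $C,c,\delta_0>0$ such that, if
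$\dist(\nu,\nu')\le\delta\le\delta_0$, then
\[
-C\delta^c\le L_k(\nu')-L_k(\nu)\le\frac{C}{\log(1/\delta)}
\qquad\text{for }k=1,\dots,d.
\]
If $k=d$ or $\lambda_k(\nu)>\lambda_{k+1}(\nu)$, the upper bound may be replaced
by $C\delta^c$.
\end{maintheorem}

The estimate in Theorem~\ref{t.finite} follows, since $\lambda_k=L_k-L_{k-1}$.
Complex matrices are covered by viewing $\mathbb C^d$ as $\R^{2d}$.

\section{Continuity of Lyapunov exponents}

We now drop the assumption that the matrices are independent.

\subsection{Linear cocycles}

Let $f:\Sigma\to\Sigma$ be a two-sided mixing subshift of finite type, and let
$0<\theta<1$. A function on $\Sigma$ is \emph{$\theta$-H\"older} with constant $M$
if it varies by at most $M\theta^m$ among sequences $\omega=(\omega_t)$ that agree
for $|t|<m$. The H\"older norm is the supremum norm plus the least such $M$. For a
$\theta$-H\"older cocycle $A:\Sigma\to\GL(d,\R)$ put
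$A^n(\omega)=A(f^{n-1}\omega)\cdots A(\omega)$ and
\[
\chi(A)=\lim_{n\to\infty}\sup_\omega
\big(\|A^n(\omega)\|\,\|A^n(\omega)^{-1}\|\big)^{1/n}.
\]
The cocycle is \emph{fiber bunched} if $\theta\chi(A)<1$.

A \emph{Gibbs measure} is an equilibrium state of a H\"older potential. It is
determined by its transition function $p$, the conditional probability of
$\omega_0$ given $(\omega_t)_{t<0}$, and $\log p$ is H\"older with some parameter
$\theta_0<1$. Fix $\theta_0$ and $M$. A \emph{$\delta$-perturbation} of $(A,p)$ is
a pair $(B,p')$ with $\sup\|B-A\|\le\delta$ and $\sup|\log p'-\log p|\le\delta$,
such that $B$ and $\log p'$ have H\"older constants at most $M$.

\subsection{Continuity theorem}

\begin{maintheorem}\label{t.gibbs}
The conclusions of Theorem~\ref{t.compact} hold for the $\delta$-perturbations
$(B,p')$ of $(A,p)$ in each of the following cases:
\begin{itemize}
\item[(i)] $A$ and $B$ depend only on $(\omega_t)_{t\le0}$, and
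$\theta\chi(A)^{\lfloor d/2\rfloor}<1$;
\item[(ii)] $\theta\chi(A)^{d+1}<1$.
\end{itemize}
\end{maintheorem}

For cocycles depending on a bounded number of coordinates, $\theta$ may be taken
as small as we like. So the theorem applies to all locally constant cocycles over
Markov and Gibbs measures.

Backes, Brown and Butler~\cite{BBB} proved continuity for all fiber bunched
cocycles when $d=2$. One might expect the same in every dimension, with
$\theta\chi(A)<1$ in place of (ii). This is false.

\begin{maintheorem}\label{t.example}
For every $d\ge4$ and $\theta\in(0,1)$ there are a Bernoulli measure on
$\{0,1\}^\Z$ and a cocycle $A$, depending only on $\omega_0$ and satisfying
$\theta\|A\|\,\|A^{-1}\|<1$, at which $\lambda_1$ is discontinuous for the
$\theta$-H\"older norm.
\end{maintheorem}

\subsection{Previous results}

Continuity under irreducibility assumptions is due to Furstenberg and
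Kifer~\cite{FKi} and Hennion~\cite{He}. Le Page~\cite{LP} proved H\"older
continuity for strongly irreducible contracting distributions. Kifer~\cite{Ki}
showed that the exponents may jump when a weight tends to zero, so the second term
in $\dist(\nu,\nu')$ is needed.

The paper~\cite{BV} ends by asking about higher dimensions, Markov shifts, fiber
bunched cocycles and regularity. In dimension $2$, the Markov case was settled by
Malheiro and Viana~\cite{MV} and the fiber bunched case in~\cite{BBB}. Still for
$d=2$, Tall and Viana~\cite{TV} obtained pointwise H\"older continuity when the
exponents are distinct and pointwise log-H\"older continuity in general. See
Tall~\cite{Ta} for Markov chains. The extension of these estimates to all
dimensions is raised in~\cite{AEV}.

Two recent papers are closest to Theorem~\ref{t.compact}. Liu and Viana~\cite{LV}
prove a bound $C|\log\delta|^{-\gamma}$, for some $\gamma>0$, at semisimple
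distributions whose exponents are all equal. Barrientos~\cite{Ba}, building on the
induction of~\cite{AEV}, proves pointwise H\"older continuity of $\lambda_1$ when
it is simple; see also~\cite{BSTV}. For the Wasserstein--Hausdorff distance, the
H\"older bounds in Theorem~\ref{t.compact} follow from his theorem by exterior
powers and concavity. What is new in Theorem~\ref{t.compact} is the upper bound,
and with it the sharp modulus at every point. We prove the H\"older bounds by a
different method, which does not use~\cite{AEV} and also gives
Theorem~\ref{t.gibbs}. As far as we know, even continuity is new in
Theorem~\ref{t.gibbs} when $d\ge3$.

The order $1/\log(1/\delta)$ is known to occur in families of $2\times2$ matrices
going back to Derrida and Hilhorst~\cite{DH}; see~\cite{GG,DSS}. The discontinuous
H\"older cocycles of~\cite{BV} and Butler~\cite{Bu} are not fiber bunched.

We use several known tools: the equator of~\cite{FKi,He}, Furstenberg's martingale
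and maximal mass arguments~\cite{Fu,BL}, the holonomies of~\cite{BGV}, and the
avalanche principle~\cite{GS,DK}. An induction on the dimension of subspaces near
the equator also appears in~\cite{AEV}.

\medskip
Section~\ref{s.proof} reduces Theorems~\ref{t.compact} and~\ref{t.gibbs} to three
propositions. Two of them concern the unperturbed cocycle and are proved in
Section~\ref{s.unperturbed}. The third is proved in Section~\ref{s.key}.
Section~\ref{s.final} contains the examples.

\section{Proof of Theorems~\ref{t.compact} and~\ref{t.gibbs}}\label{s.proof}

The constants $C,K,c>0$ are independent of the perturbation and of $\delta$, which
is always small. We write $a\lesssim b$ for $a\le Cb$, and $a^\pm=\max(\pm a,0)$.
Fix $\Lambda\ge1$ such that all matrices and their inverses have norm at most
$e^\Lambda$.

\subsection{Preliminary reductions}

Take $\chi>\chi(A)$ so close to $\chi(A)$ that the hypothesis of
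Theorem~\ref{t.gibbs} holds for $\chi$. Then
$\|B^n\|\,\|(B^n)^{-1}\|\le K\chi^n$ for all small perturbations.

Case (ii) reduces to case (i) by Sinai's classical device. Let $\hat\omega$ agree
with $\omega$ for $t\le0$ and have a future that depends only on $\omega_0$. The
matrices $B^n(f^{-n}\omega)B^n(f^{-n}\hat\omega)^{-1}$ converge to a limit
$U(\omega)$, with error $O((\theta\chi)^n)$. If $\omega$ is changed at $|t|\ge2n$,
each of the two products is multiplied on the left by
$I+O(\sum_{i\le n}\theta^{2n-i}\chi^i)=I+O((\theta\chi)^n)$. Hence $U$ is
$(\theta\chi)^{1/2}$-H\"older. The cohomologous cocycle
$U(f\omega)^{-1}B(\omega)U(\omega)$ depends only on $(\omega_t)_{t\le1}$, and
$(\theta\chi)^{1/2}\chi^{d/2}<1$. Taking $n$ to be a small multiple of
$\log(1/\delta)$ shows that the cocycles obtained from $A$ and $B$ are
$O(\delta^c)$ apart. After shifting the index, we are in case (i).

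Next, $L_k$ is the top exponent of $\wedge^kA$, and
$\chi(\wedge^kA)\le\chi(A)^{\lfloor d/2\rfloor}$. So it is enough to study top
exponents in two situations, which we treat together:
\begin{itemize}
\item[(R)] the symbols $\omega_t$ are independent matrices, with law $\nu$ for $A$
and $\nu'$ for $B$;
\item[(G)] the measures are Gibbs, the cocycles depend only on the past, and
$\theta\chi<1$.
\end{itemize}
In case (R) choose any $\theta>0$ with $\theta\chi<1$.

The \emph{past} at time $t$ is $x_t=(\omega_s)_{s\le t}$. It determines the matrix
applied between the times $t-1$ and $t$. Let $B^{s,t}$ be the product applied
between $s$ and $t$. Let $\PP$ be the stationary law, and $\PP_x$ the law given
$x_0=x$; each cocycle is taken with its own law. The \emph{type} of a past is its
last symbol in case (G). In case (R) there is a single type. We use three standard
facts.

\smallskip
(F1) If $x,x'$ have the same type, then $d\PP_x/d\PP_{x'}\le K$. This density is
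exponentially close to $1$ in the number of final symbols shared by $x$ and $x'$.
At some fixed time $t_0$, every type has $\PP_x$-probability at least $1/K$. A
\emph{future event at time $s$} is an event $Y$ determined by the type of $x_s$ and
by $(\omega_t)_{t>s}$. For such events $\PP(Y\mid x_s)\le K\PP(Y)$.

\smallskip
(F2) For $x,x'$ of the same type and a common future, the \emph{holonomy}
$H=\lim_nB^{0,n}(x')^{-1}B^{0,n}(x)$ exists. Holonomies compose, and
$B^{0,n}(x')H=H_nB^{0,n}(x)$, where $H_n$ is the holonomy from $x_n$ to $x_n'$. If
$x$ and $x'$ share $m$ final symbols, then $\|H^{\pm1}-I\|\le K\theta^m$, because
the $n$th increment in the limit is $O(\theta^m(\theta\chi)^n)$. Truncating the
limit shows that the holonomies of $A$ and $B$ differ by at most $\delta^{c_1}$,
for some $c_1>0$. In case (R), $H=I$.

\smallskip
(F3) Starting from any past, the two processes have a Markovian coupling in which,
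outside probability $Kn\delta$, the first $n$ matrices differ by at most $\delta$.
In case (G) the symbols then agree. In case (R) this uses Markov's inequality and
replaces $\delta$ by $C\sqrt\delta$, which is harmless; moreover every matrix of
$\supp\nu'$ is within $\delta$ of $\supp\nu$.

\smallskip
By (F1) and (F2), an estimate on the norms $\|B^{0,n}\|$ that holds for $\PP$, or
for one past of each type, holds for all $\PP_x$ and for $\PP$. The cost is a
bounded factor in the norms and in the probabilities. We call this \emph{changing
the past}.

\subsection{Three propositions}

For the unperturbed cocycle put
\[
R_n=\max_{0\le s\le t\le n}\big(\log\|A^{s,t}\|-(t-s)\lambda_1(A)\big).
\]

\begin{proposition}\label{p.fluct}
$\EE_xR_n\lesssim\sqrt n$ for all $x$ and $n$.
\end{proposition}

\begin{proposition}\label{p.equator}
Suppose $\lambda_1(A)>\lambda_2(A)$. There is a $\theta$-H\"older family of proper,
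possibly zero, subspaces $E_x$, constant in case \textup{(R)}, with the following
properties. It is invariant under $A$ and its holonomies,
$\lambda_1(A|E)\le\lambda_2(A)$, and for all $v\notin E_x$ and $s>0$,
\[
\PP_x\big(\dist(A^{0,n}v,E_{x_n})\le e^{n\lambda_1(A)-s}\dist(v,E_x)\big)
\lesssim e^{-cs^2/n}.
\]
\end{proposition}

We call $E$ the \emph{equator}. In dimension one we set $\lambda_2=-\infty$. The
key step is the following.

\begin{proposition}\label{p.key}
If $\lambda_1(A)>\lambda_2(A)$, then
$|\lambda_1(B)-\lambda_1(A)|\lesssim\delta^c$.
\end{proposition}

Let us deduce the theorems. Proposition~\ref{p.key}, applied to $\wedge^kA$, gives
the H\"older estimate for $L_k$ when $k=d$ or $\lambda_k(A)>\lambda_{k+1}(A)$.
Between two consecutive such indices, counting $k=0$ as one of them, the function
$k\mapsto L_k(A)$ is affine and $k\mapsto L_k(B)$ is concave. This gives the lower
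bound for every $k$.

It remains to prove $\lambda_1(B)\le\lambda_1(A)+C/L$, where $L=\log(1/\delta)$.
Multiplying all matrices by a scalar, assume $\lambda_1(A)=0$. By
Proposition~\ref{p.fluct} there is $N=\lfloor cL^2\rfloor$ with
$\PP_x(R_N>L/2)\le1/2$. Couple the processes as in (F3). Let $\tau$ be the first
time $t$ with $R_t>L/2$ or $t=N$. Then $R_\tau\le L/2+\Lambda$ and
$\EE_x\tau\ge N/2$. When the coupling succeeds, expanding the product in powers of
$B-A$ gives
\[
\|B^{0,\tau}\|\le e^{R_\tau}\big(1+\delta e^{R_\tau}\big)^N\le e^L.
\]
Therefore
\[
\EE_x\log\|B^{0,\tau}\|\le L+K\Lambda N^2\delta\le\frac CL\,\EE_x\tau .
\]
Restart the coupling at time $\tau$, and continue until time $n$ is passed.
Submultiplicativity gives $\EE\log\|B^{0,n}\|\le Cn/L+O(N)$. Now let $n\to\infty$.
\qed

\section{The unperturbed cocycle}\label{s.unperturbed}

In this section we enlarge the class of systems so that it is closed under finite
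covers. In case (G) the subshift need only be transitive, and $X$ is the compact
space of pasts. In case (R) we allow an irreducible Markov chain on a finite set
$X$, in which the next state and the next matrix have a compactly supported law
depending on the present state. The state then plays the role of both the past and
its type. In each case the stationary law is ergodic, and changing the past remains
valid. Every nonempty open subset of $X$ is reached in bounded expected time.

\subsection{Stationary measures}

For a subspace or a vector $F$, let $N_\rho(F)$ be the set of projective classes of
linear forms $\zeta$ with $\|\zeta|F\|\le\rho\|\zeta\|$. Put $F^\perp=N_0(F)$.

Let $\eta_x^n$ be the $\PP_x$-law of the class of $\zeta A^{0,n}$, where $\zeta$ is
independent and uniform on the unit sphere. By (F1) and (F2) the maps
$x\mapsto\eta^n_x$ are equicontinuous. Let $x\mapsto\eta_x$ be a uniform limit
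point of their Ces\`aro averages. It is continuous, and $\eta_x$ is the
$\PP_x$-average of the image of $\eta_{x_1}$ under $\zeta\mapsto\zeta A^{0,1}$. By
(F1) and (F2) again, if $x$ and $x'$ share $m$ final symbols, then
\begin{equation}\label{e.near}
\eta_{x'}\big(N_{C\theta^m}(F)\big)\ge\eta_x(F^\perp)-o(1)
\qquad\text{uniformly as }m\to\infty.
\end{equation}
We call $\eta$ \emph{proper} if $\eta_x(v^\perp)=0$ for all $x$ and all $v\ne0$.

\begin{lemma}\label{l.cover}
If $\eta$ is not proper, there are $\alpha>0$, $1\le j<d$, and a set $Y$ of pairs
$(x,F)$ with $\dim F=j$ and $\eta_x(F^\perp)=\alpha$, such that:
\begin{itemize}
\item $Y$ is invariant under the transitions $(x,F)\mapsto(x_1,A^{0,1}F)$;
\item $Y$ is a disjoint union of at most $1/\alpha$ graphs of $\theta$-H\"older
maps defined on $X$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $j$ be the largest dimension of a subspace $F$ with $\eta_x(F^\perp)>0$ for
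some $x$. On pairs with $\dim F=j$, the function $\eta_x(F^\perp)$ is upper
semicontinuous and harmonic for the transitions. Let $\alpha$ be its maximum and
$Y$ the set where it is attained. Then $Y$ is closed and invariant. For distinct
$F,F'$ in a fiber $Y_x$, the set $F^\perp\cap F'^\perp$ is $\eta_x$-null. Hence
$\#Y_x\le1/\alpha$.

By compactness there is $\rho>0$ such that $\eta_x(N_\rho(G))\le\alpha/4$ whenever
$\dim G=j+1$, and $\eta_x(N_\rho(F))\le5\alpha/4$ whenever $\dim F=j$. Let $(x,F)$
and $(x',F')$ belong to $Y$, where $x,x'$ share $m$ final symbols, $m$ is large,
and $0<t=\dist(F,F')\le\rho/2$. The sets $N_{C\theta^m}(F)$ and $F'^\perp$ both lie
in $N_\rho(F')$. By \eqref{e.near}, their intersection has $\eta_{x'}$-measure at
least $\alpha/2$. This intersection lies in $N_{C'\theta^m/t}(G)$, where $G$ is
spanned by $F$ and a unit vector of $F'$ farthest from $F$. Therefore
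$t\lesssim\theta^m$.

Taking $x=x'$ shows that the points of each fiber are $\rho/2$-separated. So
$\#Y_x$ is upper semicontinuous. It does not decrease along transitions. The set
where it is maximal is thus closed and invariant, and hence equals $X$. It follows
that the fibers vary continuously, and $t\lesssim\theta^m$ shows that the local
branches are $\theta$-H\"older. They define global branches because $X$ is totally
disconnected.
\end{proof}

The transitions permute the branches, by a permutation that in case (G) depends on
boundedly many symbols. Adding the branch to the state, and recoding by long words,
splits $Y$ into finitely many irreducible systems of our class. Each of them covers
$X$. Over each of them the lifted cocycle has a $\theta$-H\"older invariant
subbundle, namely $F$.

\begin{lemma}\label{l.proper}
If $\eta$ is proper, then $\EE_xR_n\lesssim\sqrt n$, and for unit vectors $v$,
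\begin{equation}\label{e.azuma}
\PP_x\Big(\max_{t\le n}\big|\log|A^{0,t}v|-t\lambda_1\big|\ge s\Big)
\lesssim e^{-cs^2/n}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\rho>0$ with $\eta_x(N_\rho(v))\le1/8$ for all $x$ and $v$. The quantity
$\eta_{x_n}\{\zeta:\zeta A^{0,n}\in N_\rho(v)\}$ is a martingale that starts at
most at $1/8$. Suppose $|A^{0,n}v|\le\rho^2\|A^{0,n}\|$. Then
$\zeta A^{0,n}\in N_\rho(v)$ for every $\zeta$ outside $N_\rho(u)$, where $u$ is
the image of the most expanded direction. So the martingale is at least $7/8$. By
Doob's inequality, this happens for some $n$ with probability at most $1/7$.

The process $D_n=\log(\|A^{0,n}\|/|A^{0,n}v|)$ is subadditive along the chain
$(x_t,[A^{0,t}v])$ and has bounded increments. The strong Markov property now gives
\begin{equation}\label{e.tail}
\PP_x\big(\sup\nolimits_nD_n>Ck\big)\le7^{-k}\qquad\text{for all }k\ge1.
\end{equation}

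Next, $a_n(x)=\EE_x\log\|A^{0,n}\|$ has bounded oscillation in $x$. Indeed,
$a_n(x)=\EE_xa_n(x_\tau)+O(\EE_x\tau)$ for every stopping time $\tau$. So, up to a
bounded error, we may assume that $x$ shares $m$ final symbols with a fixed past
$x^*$, where $m$ is large and fixed. (If $X$ is finite, we may assume $x=x^*$.)
Couple the two futures so that they agree as long as possible. They first disagree
at time $i$ with probability $O(\theta_0^{m+i})$, and on that event the conditional
expectations differ by at most $\osc a_n+O(i)$. If they agree up to time $n$, the
logarithms of the norms differ by $O(1)$. Thus
$|a_n(x)-a_n(x^*)|\le C+\frac14\osc a_n$, and so $\osc a_n\lesssim1$.

By the Markov property,
$\inf_{x,v}\EE_x\log|A^{0,n}v|\le n\lambda_1\le\sup_xa_n(x)$. Together with
\eqref{e.tail}, this yields $\EE_x\log|A^{0,n}v|=n\lambda_1+O(1)$ uniformly. Hence
the martingale $\EE(\log|A^{0,n}v|\mid\omega_1,\dots,\omega_t)$ equals
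$\log|A^{0,t}v|+(n-t)\lambda_1+O(1)$, and its increments are bounded. Azuma's
maximal inequality gives \eqref{e.azuma}.

Finally, $\log\|A^{s,t}\|\le\log|A^{0,t}v|-\log|A^{0,s}v|+D^{(s)}$, where $D^{(s)}$
is the supremum in \eqref{e.tail} for the chain restarted at time $s$. Since
$\EE_x\max_{s\le n}D^{(s)}\lesssim\log(2n)$, the bound on $R_n$ follows.
\end{proof}

\subsection{Proof of Proposition~\ref{p.fluct}}

We use induction on $d$. If $\eta$ is proper, which is always so when $d=1$, apply
Lemma~\ref{l.proper}. Otherwise pass to an irreducible component of $Y$. In
$\theta$-H\"older orthonormal frames the cocycle becomes block triangular. Its
diagonal blocks $A'$ and $A''$ are fiber bunched, and their top exponents are at
most $\lambda_1(A)$. The off-diagonal block of $A^{s,t}$ is a sum of $t-s$ terms,
each of norm $O(\|A'^{\,u,t}\|\,\|A''^{\,s,u-1}\|)$ with $s<u\le t$. Hence
\[
R_n(A)\le R_n(A')+R_n(A'')+\log(Cn),
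\]
and the inductive hypothesis applies. \qed

\subsection{Proof of Proposition~\ref{p.equator}}

Let $E$ have maximal dimension among the $\theta$-H\"older invariant subbundles
with top exponent less than $\lambda_1(A)$, the zero bundle included. It is
invariant under holonomies, because for every $n$
\[
\dist(HE_x,E_{x'})\lesssim\chi^n\dist(H_nE_{x_n},E_{x'_n})\lesssim(\theta\chi)^n.
\]
The quotient cocycle on $\R^d/E$ has the simple top exponent $\lambda_1(A)$. In
view of \eqref{e.azuma}, it suffices to show that its family $\eta$ is proper.

By the theorem of Oseledets and changing the past, $\eta_x$ is the law of the
linear form whose kernel consists of the vectors growing at a rate less than
$\lambda_1$. So $\eta_x(F^\perp)$ is the probability that all of $F$ grows at such
a rate. Suppose $\eta$ is not proper. Over an irreducible component of $Y$, the top
exponent of the subbundle $F$ is almost surely constant, from every starting point.
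Hence $\alpha=1$, and $Y$ is a single graph. Its preimage in $\R^d$ contradicts the
maximality of $E$. \qed

\section{Proof of the Key Proposition}\label{s.key}

The obstacle is a subspace that stays near the equator for a long time $T$. During
a small fraction $\eta$ of that time it behaves like an exact equator, except with
probability $O(\eta)$. We show that a substantial loss of growth needs two nearly
independent accidents, so that its probability is only $O(\eta^2)$. This gain lets
us extend the growth estimate beyond time $T$. The argument is repeated once for
each dimension of the subspace.

For a matrix $g$, let $u(g)$ be the unit vector along the image of the most
expanded direction, so that $u(g^T)$ spans that direction. We use the avalanche
principle in the following form \cite[Proposition~2.42]{DK}.

\smallskip
(AP) There is $c>0$ with the following property. Let $0<b<1$ and $a\le cb^2$.
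Suppose $\sigma_2(g_i)<a\sigma_1(g_i)$ and
$\|g_{i+1}g_i\|>b\|g_{i+1}\|\,\|g_i\|$ for all $i$. Then $g=g_N\cdots g_1$
satisfies
\[
\log\|g\|=\sum_{i=1}^{N-1}\log\|g_{i+1}g_i\|-\sum_{i=2}^{N-1}\log\|g_i\|
+O(Na/b^2).
\]
Moreover, the directions $u(g)$ and $u(g^T)$ are within $O(a/b)$ of $u(g_N)$ and
$u(g_1^T)$, respectively.

\subsection{Short time scales}

Normalize $\lambda_1(A)=0$. Fix $\gamma>0$ with $\lambda_2(A)<-2\gamma$, and put
$\kappa=\gamma/100$. Kingman's theorem and changing the past give a block length
over which the normalized conditional expectations of the logarithmic norms of $A$,
$\wedge^2A$ and $A|E$ exceed their top exponents by less than $\kappa/4$. Azuma's
inequality along these blocks gives exponential upper deviation bounds for all
three. By (F3) the first two persist for $B$:
\begin{equation}\label{e.ldp}
\PP_x\big(\|B^{0,n}\|\ge e^{\kappa n}\ \text{ or }\
\|\wedge^2B^{0,n}\|\ge e^{-\gamma n}\big)\lesssim e^{-cn}.
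\end{equation}

Let $m=\lfloor c_0\log(1/\delta)\rfloor$, with $c_0$ so small that $\delta^{c_1}$
and $2m\delta e^{2\Lambda m}$ are less than $e^{-100\gamma m}$. Put
$r=e^{-10\kappa m}$. For a subspace $F$ at the past $x$, let $d_E(F)$ be the
largest distance from a unit vector of $F$ to $E_x$. If $F'$ is the image of $F$
under a holonomy of $B$, or under one forward or backward step of $B$, then
\begin{equation}\label{e.step}
d_E(F')\lesssim d_E(F)+r.
\end{equation}
In case (R), this is where the closeness of the supports is used.

Let $\pi$ be the projection along $E_{x_{t+m}}$ onto its orthogonal complement.
Call the time $t$ \emph{typical} if $g=B^{t,t+m}$ satisfies
\begin{gather*}
\|g\|\le e^{\kappa m},\qquad \|\pi g\|\ge e^{-\kappa m},\qquad
\|B^{t,t+2m}\|\ge e^{-2\kappa m},\\
\|\wedge^2g\|\le e^{-\gamma m},\qquad \|g|E_{x_t}\|\le e^{-\gamma m}.
\end{gather*}
Then $d_E(u(g))\ge e^{-3\kappa m}$, and $\|g|F\|\le e^{-\kappa m}$ whenever
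$d_E(F)\le r$. Consecutive typical blocks satisfy (AP) with $a=2e^{-98\kappa m}$
and $b=e^{-4\kappa m}/2$.

By Proposition~\ref{p.equator}, the upper deviation bounds and (F3), there is
$\vep_0=\delta^c$, with $\vep_0^{10}\ge e^{-\kappa m}$, for which the following
holds. Given any past and any unit vector $v$ with $d_E(v)\ge r$, outside
probability $\vep_0^{10}$ the time $0$ is typical and
\begin{equation}\label{e.short}
|B^{0,m}v|\ge e^{-12\kappa m}.
\end{equation}
Typicality has this probability also when no such $v$ is specified.

Let $n$ be a multiple of $m$ in $[\vep_0^{-2},\vep_0^{-6}]$. Outside probability
$\vep_0$, the coupling succeeds and all multiples of $m$ below $n$ are typical.
Applying (AP) to both cocycles then gives $\log\|B^{0,n}\|=\log\|A^{0,n}\|+O(1)$.
Propositions~\ref{p.fluct} and~\ref{p.equator} give
$\EE_x|\log\|A^{0,n}\||\lesssim\sqrt n$. Hence
\begin{equation}\label{e.start}
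\EE_x\big|\log\|B^{0,n}\|\big|\lesssim\vep_0n .
\end{equation}
In particular $\lambda_1(B)\lesssim\vep_0$. Only the lower bound remains.

Fix multiples $n_0\ge\vep_0^{-2}$ and $n_1\ge\vep_0^{-3}$ of $m$, as small as
possible. Put $\varphi_t=n_0^{-1}(\log\|B^{t,t+n_0}\|)^+$. Tiling an interval by
blocks of length $n_0$ and averaging over the offset gives
\begin{equation}\label{e.phi}
\log\|B^{s,t}\|\le\sum_{s\le i<t}\varphi_i+2\Lambda n_0 .
\end{equation}
Let $\Phi_n$ be the right-hand side for $s=0$ and $t=n$. It bounds the logarithmic
norms of all products within $[0,n]$.

A subspace $F$ is \emph{trapped on $[0,n]$} if $d_E(B^{0,t}F)\le r$ for
$0\le t\le n$. In that case
\begin{equation}\label{e.psi}
\log\|B^{s,t}|B^{0,s}F\|\le-\kappa(t-s)+\Psi_n\qquad\text{for }0\le s\le t\le n,
\end{equation}
where $\Psi_n$ is $Cm$ times one plus the number of non-typical multiples of $m$ in
$[0,n]$. For $n\ge n_1$ we have $\EE_x(\Phi_n+\Psi_n)\lesssim\vep_0n$.

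\subsection{Scales with good growth}

Define the \emph{defect} $\Delta(n)=-\frac1n\EE\log\|B^{0,n}\|$, which tends to
$-\lambda_1(B)$. Suppose $\Delta(n)\le\vep$, with $\vep\ge\vep_0$, and let
$n_1\le s\le n$. Cut $[0,n]$ into blocks of length $s$, and bound the remainder by
\eqref{e.phi}. This gives $\Delta(s)\lesssim\vep$. Using \eqref{e.phi} again and
changing the past, we get
\begin{equation}\label{e.mono}
\EE_x\big|\log\|B^{0,s}\|\big|\lesssim\vep s\qquad\text{for all }x.
\end{equation}

\begin{lemma}\label{l.regular}
Suppose $\Delta(2n)\le\vep$, with $\vep\ge\vep_0$, and let $n_1\le s\le n$.
\begin{itemize}
\item[(a)] If $|v|=1$ and $d_E(v)\ge r$, then
$\PP_x\big(|B^{0,s}v|<e^{-15\kappa m}\|B^{0,s}\|\big)\lesssim\vep$.
\item[(b)] $\PP\big(d_E(u(B^{0,s}))<e^{-4\kappa m}\big)\lesssim\vep$.
\end{itemize}
\end{lemma}

\begin{proof}
Call $i$ bad if $\|B^{i,i+t}\|\le e^{-\kappa t}$ for some $t\in[n_1,n]$, and let
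$p$ be the probability of this event. Proceeding from left to right, cover the bad
points of $[0,n)$ by disjoint intervals $[i,i+t)$ of this kind. Their total length
$\ell$ has expectation at least $pn$, and there are at most $\ell/n_1$ of them.
Applying \eqref{e.phi} to the gaps,
\[
\log\|B^{0,2n}\|\le-\kappa\ell+\Phi_{2n}+2\Lambda n_0\ell/n_1
\le-\kappa\ell/2+\Phi_{2n}.
\]
Taking expectations gives $p\lesssim\vep$.

Change the past and use \eqref{e.ldp}. Outside $\PP_x$-probability $C\vep$, we have
$\sigma_2(B^{0,t})\le e^{-96\kappa t}\sigma_1(B^{0,t})$ for all $t\in[n_1,n]$, all
multiples of $m$ below $n_1$ are typical, and \eqref{e.short} holds. Multiplying
$g$ on the left by one more matrix moves the direction $u(g^T)$ by
$O(\sigma_2(g)/\sigma_1(g))$. Combining this with (AP), the most expanded
directions of $B^{0,s}$ and $B^{0,m}$ are within $e^{-90\kappa m}$. By
\eqref{e.short}, the component of $v$ along the latter is at least
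$e^{-14\kappa m}$. This proves (a).

The same argument, covering from right to left, applies to the products
$B^{s-t,s}$. It shows that outside probability $C\vep$ the time $s-m$ is typical
and $u(B^{0,s})$ is within $e^{-90\kappa m}$ of $u(B^{s-m,s})$. This proves (b).
\end{proof}

\subsection{Trapped subspaces}

Let $q_j(n)$ be the supremum, over all pasts $x$ and all $j$-dimensional $F$, of
$\PP_x(F\text{ is trapped on }[0,n])$. By the Markov property,
$q_j(n+n')\le q_j(n)q_j(n')$. Put
\[
T_j=\sup\{n:q_j(n)\ge1/2\}\in[0,\infty],\qquad\sup\emptyset=0 .
\]
Then $T_j=0$ for $j>\dim E$.

Call a quantity \emph{negligible} if it is $O(\delta^c)$ for some $c>0$. In this
subsection and the next, we fix $0\le j\le\dim E$, a negligible $\vep\ge\vep_0$,
and an integer $h$, and we assume
\begin{equation}\label{e.H}
T_{j+1}+n_1\le\vep h\qquad\text{and}\qquad\Delta(2h)\le\vep .
\end{equation}

\begin{lemma}\label{l.large}
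If $\dim S=j+1$, then $\EE_x(\log\|B^{0,h}|S\|)^-\lesssim\vep h$ for all $x$.
\end{lemma}

\begin{proof}
Let $\tau$ be the first time with $d_E(B^{0,\tau}S)>r$. Submultiplicativity gives
$\EE_x\tau\lesssim T_{j+1}+1\le\vep h$. At time $\tau$ apply
Lemma~\ref{l.regular}(a) to a unit vector of $B^{0,\tau}S$ at distance more than
$r$ from $E$. Outside probability $C\vep$,
\[
\log\|B^{0,h}|S\|\ge-2\Lambda\tau-15\kappa m+\log\|B^{\tau,\tau+h}\|.
\]
The left-hand side is always at least $-\Lambda h$. Now use \eqref{e.mono}.
\end{proof}

\begin{lemma}\label{l.quotient}
Let $\dim F=j$, $v\notin F$, and $Q_t=\dist(B^{0,t}v,B^{0,t}F)/\dist(v,F)$. For all
$x$ and all $n\ge h/\vep$,
\[
\EE_x\Big[\mathbf 1_{\{F\text{ trapped on }[0,n]\}}\max_{t\le n}(\log Q_t)^-\Big]
\lesssim\vep n .
\]
\end{lemma}

\begin{proof}
The quantity $\log Q_t$ is additive along the chain and has increments bounded by
$\Lambda$. So it suffices to bound the expectation of $(\log Q_h)^-$ by $C\vep h$
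on the event that $F$ is trapped on $[0,h]$.

Let $S=F\oplus\R v$ and $\Theta=(\log\|B^{0,h}|S\|)^-$. Write the restriction of
$B$ to the images of $S$ in triangular form, and expand the product. By
\eqref{e.psi},
\[
e^{-\Theta}\lesssim e^{\Psi_h}\sum_{t=0}^hQ_te^{-\kappa(h-t)} .
\]
Thus $Q_te^{-\kappa(h-t)}\ge e^{-\Theta-\Psi_h}/(Ch)$ for some $t$. Since
$Q_t\le e^{\Phi_h}$, this forces $h-t\lesssim\Theta+\Phi_h+\Psi_h+\log h$. As
$Q_h\ge Q_te^{-\Lambda(h-t)}$, the same bound holds for $(\log Q_h)^-$. Now apply
Lemma~\ref{l.large}.
\end{proof}

\subsection{Beyond the trapping time}

\begin{proposition}\label{p.beyond}
Assume \eqref{e.H}, with $j\ge1$, and let $T$ be an integer with
$h/\vep^2\le T\le T_j$. Then there is $n^*\ge\vep^{-1/4}T$ with
$\Delta(n^*)\lesssim\vep^{1/4}$.
\end{proposition}

Put $\eta=\vep^{1/2}$. Let $J$ be a large constant, to be fixed below. The implicit
constants in probability bounds may depend on $J$. Let $n$ be the least multiple of
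$J$ above $\eta T$, and put $\ell=n/J$ and $D=4\Lambda\ell$.

Since $q_j(T)\ge1/2$, submultiplicativity gives $1-q_j(4n+t_0)\lesssim\eta$. Take a
nearly optimal pair and condition on its first $t_0$ steps. By (F1), we obtain for
each type a \emph{reference past} and a $j$-dimensional \emph{reference subspace}
that is trapped on $[0,4n]$ outside probability $C\eta$. Lemma~\ref{l.quotient} and
changing the past give
\begin{equation}\label{e.eta}
\Delta(4n)\lesssim\eta .
\end{equation}

For a time $b$, take the reference past of the same type as $x_b$, and follow it by
the symbols $\omega_{b+1},\omega_{b+2},\dots$. Let $Z_b$ be the event that the
reference subspace is then trapped for $4n$ steps. It is a future event at time
$b$, and $\PP(Z_b^c\mid x_b)\lesssim\eta$. Let $F^b$ be the image of the reference
subspace under the holonomy to the actual past $x_b$. In case (G), $F^b$ depends on
the future. The next lemma uses fiber bunching to show that this does no harm.

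\begin{lemma}\label{l.fast}
There is $C_1$, independent of $J$, such that for every past $x$ and every unit
vector $v$,
\[
\PP_x\Big(Z_0,\ \dist(v,F^0)\ge e^{-D},\ \min_{t\le4n}|B^{0,t}v|<e^{-C_1D}\Big)
\lesssim\vep .
\]
\end{lemma}

\begin{proof}
Let $k$ be the least integer with $K(\theta\chi)^k\le e^{-4D}$. Then $k\le CD$,
with $C$ independent of $J$, and $k\le n$ if $J$ is large. For $t\le k$ use
$|B^{0,t}v|\ge e^{-\Lambda k}$.

Let $x^*$ and $F$ be the reference past and subspace of the type of $x$. Put
$F'=B^{0,k}(x^*)F$, and let $v'$ be the unit vector along $B^{0,k}(x)v$. Both are
determined by the first $k$ symbols. If $\dist(v,F^0)\ge e^{-D}$, then
\[
\dist(v',H_kF')\ge e^{-D}/(K\chi^k)\ge e^{3D}\theta^k .
\]
Since $\|H_k-I\|\le K\theta^k$, we get $\dist(v',F')\ge e^{2D}\theta^k$.

Apply Lemma~\ref{l.quotient} to $F'$ and $v'$ at the past $x_k^*$, together with
\eqref{e.phi}, Markov's inequality and (F1). On $Z_0$, outside probability $C\vep$,
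we have for $k\le t\le4n$
\[
|B^{k,t}(x^*)v'|\ge e^{3D/2}\theta^k\qquad\text{and}\qquad
\|B^{k,t}(x^*)\|\le e^{D/2}.
\]
Now $B^{k,t}(x)v'=H_tB^{k,t}(x^*)H_k^{-1}v'$, and $|H_k^{-1}v'-v'|\le K\theta^k$.
Hence $|B^{k,t}(x)v'|\ge\theta^k$, and so
$|B^{0,t}v|\ge e^{-\Lambda k}\theta^k\ge e^{-C_1D}$.
\end{proof}

For $s\le b$, let $f_s^b$ be the value of $d_E((B^{s,b})^{-1}F^b)$ when $x_s$ is
replaced by the reference past of its type. It depends only on that type and on the
symbols after $s$. The subspace $(B^{s,b})^{-1}F^b$ is equivariant under
holonomies. So by \eqref{e.step}, replacing one past by another of the same type
changes $d_E+r$ by a bounded factor. Also,
\begin{equation}\label{e.f}
f_b^b\le r\qquad\text{and}\qquad f_{s-1}^b\lesssim f_s^b+r .
\end{equation}
Put $r_1=e^{-7\kappa m}$.

\begin{lemma}\label{l.calm}
$\PP\big(f_s^b>r_1\text{ for some }s\in[b-\ell,b]\big)\lesssim\eta$.
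\end{lemma}

\begin{proof}
This is a future event at time $a=b-\ell$. By (F1), we may assume that $x_a$ is a
reference past, with reference subspace $F$. We may also restrict to $Z_a\cap Z_b$.

Choose an orthonormal basis of $B^{a,b}F$, as a function of $x_b$. By
\eqref{e.psi}, outside probability $C\vep$, the matrix $B^{b,b+n}$ contracts each
basis vector by $e^{-\kappa n/2}$. This is less than $e^{-C_1D}$ if $J$ is large.
By Lemma~\ref{l.fast}, outside probability $C\vep$ all these vectors lie within
$e^{-D}$ of $F^b$. The two subspaces have the same dimension, so
$\dist(B^{a,b}F,F^b)\lesssim e^{-D}$.

Pulling back at most $\ell$ steps multiplies this distance by at most
$e^{2\Lambda\ell}$, so it stays below $r$. Since $F$ is trapped,
$d_E((B^{s,b})^{-1}F^b)\le2r$ for $a\le s\le b$. Hence $f_s^b\le Cr<r_1$.
\end{proof}

\begin{lemma}\label{l.two}
The event $\mathcal B=\{\|B^{0,2n}\|\le e^{-\kappa n}\}$ has probability
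$O(\eta^2)=O(\vep)$.
\end{lemma}

\begin{proof}
Consider the times $\ell,2\ell,\dots,2n$. Either $Z_\ell$ holds, or $Z_{2n}$ fails,
or there is $b>\ell$ in this list for which $Z_b$ holds and $Z_{b-\ell}$ fails.

Some standard basis vector is at distance at least $d^{-1/2}$ from $F^\ell$. So on
$Z_\ell$, Lemma~\ref{l.fast} gives $\|B^{0,2n}\|\ge e^{-\Lambda\ell-C_1D}$ outside
probability $C\vep$. For large $J$ this yields
$\PP(\mathcal B\cap Z_\ell)\lesssim\vep$.

Next, $\PP(\mathcal B)\lesssim\eta$ by \eqref{e.eta} and \eqref{e.mono}, and
$\mathcal B$ is determined by $x_{2n}$. Hence
$\PP(\mathcal B\cap Z_{2n}^c)\lesssim\eta^2$.

Now fix one of the at most $2J$ values of $b$. For $b-\ell<s<b$, let $Y_s$ be the
event that $s$ is the largest time in $(b-\ell,b]$ with $f_s^b>r_1$. Let
$Y_{b-\ell}$ be the event that there is no such time and $Z_{b-\ell}$ fails. These
events are disjoint and cover $Z_{b-\ell}^c$. Each $Y_s$ is a future event at time
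$s$, and $\sum_s\PP(Y_s)\lesssim\eta$ by Lemma~\ref{l.calm}. By \eqref{e.f} and
\eqref{e.step},
\[
d_E\big((B^{s,b})^{-1}F^b\big)\le Cr_1\le\tfrac12e^{-4\kappa m}
\qquad\text{on }Y_s .
\]
Let $G_s$ be the event that $\|B^{0,s}\|\ge e^{-\ell}$ and
$d_E(u(B^{0,s}))\ge e^{-4\kappa m}$. It is determined by $x_s$. By \eqref{e.eta},
\eqref{e.mono} and Lemma~\ref{l.regular}(b), we have $\PP(G_s^c)\lesssim\eta$. So
(F1) gives
\[
\sum_s\PP(Y_s\cap G_s^c)\le K\sum_s\PP(Y_s)\,\PP(G_s^c)\lesssim\eta^2 .
\]

On $Y_s\cap G_s$, the vector $u(B^{0,s})$ is at distance at least
$\frac12e^{-4\kappa m}$ from $(B^{s,b})^{-1}F^b$. Pushing forward to time $b$, we
find that some standard basis vector $e_i$ satisfies
\[
\dist(B^{0,b}e_i,F^b)\ge e^{-(\Lambda+2)\ell}.
\]
By \eqref{e.phi}, $\|B^{0,b}\|\le e^\ell$ outside probability $C\vep$. Then the
direction of $B^{0,b}e_i$ is at distance at least $e^{-D}$ from $F^b$. Apply
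Lemma~\ref{l.fast} at time $b$ to each of the $d$ vectors $B^{0,b}e_i$, which are
determined by $x_b$. On $Z_b\cap\bigcup_s(Y_s\cap G_s)$, outside probability
$C\vep$, we get
\[
\|B^{0,2n}\|\ge e^{-(\Lambda+2)\ell-C_1D}>e^{-\kappa n},
\]
provided $J$ is large. Thus
$\PP(\mathcal B\cap Z_b\cap Z_{b-\ell}^c)\lesssim\eta^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.beyond}]
Let $N=\lceil\eta^{-3/2}\rceil$ and $g_i=B^{(i-1)n,in}$ for $1\le i\le N$. By
\eqref{e.ldp} and Lemma~\ref{l.two}, outside probability
$CN\eta^2\lesssim\eta^{1/2}$ we have for all $i$
\[
\|g_i\|\le e^{\kappa n},\qquad\|\wedge^2g_i\|\le e^{-\gamma n},\qquad
\|g_{i+1}g_i\|>e^{-\kappa n}.
\]
Then (AP) applies with $a=e^{-96\kappa n}$ and $b=e^{-3\kappa n}$. By \eqref{e.eta}
and \eqref{e.mono}, each logarithm in its formula has expected absolute value
$O(\eta n)$. On the exceptional event, $\log\|B^{0,Nn}\|\ge-\Lambda Nn$. Hence
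$\Delta(Nn)\lesssim\eta^{1/2}$, and $Nn\ge\eta^{-1/2}T$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.key}}

We prove the following statement by downward induction, for $j=\dim E+1,\dots,1$.

\smallskip
$(*)_j$ There is a negligible $\vep_*\ge\vep_0$ such that either
$\lambda_1(B)\ge-\vep_*$, or some $n_*$ satisfies $T_j+n_1\le\vep_*n_*$ and
$\Delta(n_*)\le\vep_*$.

\smallskip
For $j=\dim E+1$ we have $T_j=0$, and \eqref{e.start} applies with $n_*$ of order
$\vep_0^{-5}$. Assume that the second alternative holds in $(*)_{j+1}$. Put
$\vep=\vep_*^{1/5}$ and $h=\lfloor\vep^3n_*\rfloor$. Then \eqref{e.H} holds, by
\eqref{e.mono}. There are three cases.
\begin{itemize}
\item If $T_j\le\vep n_*$, then $(*)_j$ holds with the same $n_*$ and with $2\vep$.
\item If $\vep n_*<T_j<\infty$, apply Proposition~\ref{p.beyond} with $T=T_j$.
\item If $T_j=\infty$, apply it with $T\to\infty$ to get
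$\lambda_1(B)\ge-C\vep^{1/4}$.
\end{itemize}

Finally, suppose the second alternative holds in $(*)_1$. The same choice of $\vep$
and $h$ gives \eqref{e.H} with $j=0$. By Lemma~\ref{l.large},
$\EE_x\log|B^{0,h}v|\ge-C\vep h$ for all pasts $x$ and unit vectors $v$. Iterating
gives $\lambda_1(B)\ge-C\vep$. The induction has at most $d$ steps, so the final
error is negligible. \qed

\section{Concluding remarks}\label{s.final}

\subsection{Optimality of the modulus}

We complete the proof of Theorem~\ref{t.finite} with a short argument for an
example of the kind studied in~\cite{DH,GG,DSS}. Give weight $1/2$ to each of the
matrices
\[
\begin{pmatrix}e^{\pm1/2}&0\\0&e^{\mp1/2}\end{pmatrix}
\begin{pmatrix}1&\delta\\\delta&1\end{pmatrix}.
\]
If $d>2$, add an identity block. For $\delta=0$ all exponents vanish.

Let $\delta>0$ and $L=\log(1/\delta)$. For a positive vector put $z=\log(v_1/v_2)$.
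One step sends $z$ to $z+y\pm1$, where $y=\log(1+\delta e^{-z})-\log(1+\delta e^z)$
and $|z+y|\le L$. It increases $\log(v_1v_2)$ by
$w=\log(1+\delta e^{-z})+\log(1+\delta e^z)\ge|y|$. Take a stationary law for $z$
on $[-L-1,L+1]$. Then $\EE z^2=\EE(z+y)^2+1$, and so $1\le(2L+1)\EE|y|$. Therefore
\[
\lambda_1=\tfrac12\,\EE w\ge\frac1{4\log(1/\delta)+2}.
\]

\subsection{An example of discontinuity}

We prove Theorem~\ref{t.example}. As in~\cite{BV,Bu}, the perturbation acts along
the orbit of a rare word and cancels the growth of the top direction. Two features
make this possible under fiber bunching. A small entry placed in the middle of the
word is amplified by both halves of the word. An auxiliary, slowly contracted
direction carries the corrections that make the cancellation exact.

Define $\rho>1$ by $\theta=\rho^{-1.01}$. Put $\lambda=\rho^{-0.001}$,
$a(0)=\rho^{-1}$ and $a(1)=\rho$. Let $\mu$ be the Bernoulli measure giving the
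symbol $1$ probability $10^{-4}$. Use a basis $e_-,e_0,e_+,e_*$ of $\R^4$, and let
$E_{ij}$ be the matrix unit sending $e_j$ to $e_i$. Put
\[
A(\omega)=\diag\big(a(\omega_0),1,a(\omega_0),\lambda\big)+\beta(E_{0-}+E_{+0}).
\]
For $d>4$, append diagonal entries $\lambda$. If $\beta>0$ is small, then
$\theta\|A\|\,\|A^{-1}\|<1$. The cocycle is triangular, and $\lambda_1(A)=0$.

For large $n$, let $W$ be the cylinder defined by $\omega_t=1$ for $-n\le t<n$ and
$\omega_{-n-1}=\omega_n=0$. On $W$ put
\[
x_i=a(\omega_{-n-1})\cdots a(\omega_{-n-i}),\qquad
y_i=a(\omega_n)\cdots a(\omega_{n+i-1}).
\]
Call $\omega\in W$ \emph{tame} if $x_i,y_i\le\rho^{-0.999i}$ for all $i\ge1$. Given
$W$, this has a positive probability $c_2$, independent of $n$. Define
\[
X_k=\beta\sum_{i=0}^n\rho^i+\beta\rho^n\sum_{i=1}^k\min(x_i,\rho^{-0.999i}),
\]
and define $Y_k$ in the same way from the $y_i$. All of these are of order
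$\rho^n$. Put $k_0=20n$ and $\alpha=\rho^{-2n}$, and for $k,l\ge k_0$ let
\[
Z_{k,l}=(1+\alpha^2)\frac{X_kY_l}{X_{k_0}Y_{k_0}}-1=\alpha^2+O(\rho^{-19n}).
\]
Starting from $U_{k_0}=V_{k_0}=\alpha$, set
\[
U_k=U_{k-1}\frac{Z_{k,k}}{Z_{k-1,k}},\qquad
V_k=V_{k-1}\frac{Z_{k-1,k}}{Z_{k-1,k-1}}.
\]
Then $U_kV_k=Z_{k,k}$. The ratios are $1+O(\alpha^{-2}\rho^{-0.999k})$, so $U_k$
and $V_k$ converge and remain of order $\alpha$.

For $t\in\Z$, let $\Gamma_t$ vanish outside $W$. On $W$, let it be the sum of those
of the following matrices that are assigned to time $t$, where $k>k_0$ and
$s_k=\lfloor k/2\rfloor$:
\[
\begin{array}{ll}
-(1+\alpha^2)(X_{k_0}Y_{k_0})^{-1}E_{-+}&\text{at time }0,\\[2pt]
\alpha\lambda^{-1}E_{*0}&\text{at time }-1,\\[2pt]
\alpha\lambda^{-1}E_{0*}&\text{at time }1,\\[2pt]
(U_k-U_{k-1})\lambda^{-s_k}E_{*0}&\text{at time }-s_k,\\[2pt]
(V_k-V_{k-1})\lambda^{-s_k}E_{0*}&\text{at time }s_k.
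\end{array}
\]
Finally, put
$B_n(\omega)=A(\omega)\big(I+\sum_{t\in\Z}\Gamma_t(f^{-t}\omega)\big)$.

\begin{lemma}
$B_n\to A$ in the $\theta$-H\"older norm.
\end{lemma}

\begin{proof}
A function $g$ that depends only on the coordinates $|t|\le R$ has H\"older norm at
most $3\theta^{-R}\sup|g|$. So the terms at times $\pm1$ contribute
$O(\rho^{-0.99n})$. For the term at time $0$, write $(X_{k_0}Y_{k_0})^{-1}$ as a
telescopic sum of the functions $(X_kY_k)^{-1}$. Its contribution is at most
\[
C\sum_{0\le k\le20n}\rho^{-2n-0.999k}\,\theta^{-n-k}\lesssim\rho^{-0.77n}.
\]

Next consider
\[
U_k-U_{k-1}=\frac{(1+\alpha^2)\,U_{k-1}\,(X_k-X_{k-1})\,Y_k}
{X_{k_0}Y_{k_0}Z_{k-1,k}} .
\]
It is $O(\alpha^{-1}\rho^{-0.999k})$, and it depends only on the coordinates in
$[-n-k,n+k]$. Change the coordinates from $n+l$ on, where $1\le l\le k$. Each
$\log Y_i$ changes by $O(\rho^{-0.999l})$. So each $\log Z_{i,i'}$ changes by
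$O(\alpha^{-2}\rho^{-0.999l})$, and $\log U_{k-1}$ changes by at most $Ck$ times
this amount. Hence $U_k-U_{k-1}$ changes by $O(k\alpha^{-3}\rho^{-0.999(k+l)})$.
Seen from time $-s_k$, the corresponding term therefore has H\"older norm at most
\[
C\max_{0\le l\le k}k\alpha^{-3}\rho^{-0.999(k+l)}\lambda^{-k/2}\theta^{-n-k/2-l}
\lesssim k\rho^{7.01n-0.48k}.
\]
The terms at the times $s_k$ satisfy the same bound, with past and future
exchanged. The sum over $k>20n$ tends to zero.
\end{proof}

\begin{lemma}
$\limsup_n\lambda_1(B_n)<0$.
\end{lemma}

\begin{proof}
Let $N=\lfloor c_3/\mu(W)\rfloor$, where $c_3>0$ is a small constant. Note that
$n=o(N)$. Let $G$ be the set of tame $\omega\in W$ such that $f^t\omega\notin W$
for $0<|t|\le3N$, and
\[
a(\omega_s)\cdots a(\omega_{t-1})\le\rho^{-(t-s)/2}e^{o(N)}
\qquad\text{for }-N\le s\le t\le N.
\]
By the law of large numbers, for a suitable $o(N)$ the last condition has
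conditional probability tending to one. Two occurrences of the word can overlap
only in an end symbol, so $\mu(f^{-t}W\mid W)\le2\mu(W)$ for $t\ne0$. Hence
$\mu(G)\ge c_2\mu(W)/2$ if $c_3$ is small.

Let $\omega\in G$, and ignore at first the terms coming from other occurrences of
the word. The product over $[-N,N)$ is then $\Pi_+(I+\Gamma_0)\Pi_-$, where $\Pi_-$
is the product over the negative times. Expand $\Pi_\pm$ as sums over paths of
basis vectors. In $\Pi_-$ the possible moves are from $e_-$ to $e_0$, and from
$e_0$ to $e_+$ or $e_*$. In $\Pi_+$ they are from $e_-$ or $e_*$ to $e_0$, and from
$e_0$ to $e_+$. So a path makes at most two moves in each of them, and all partial
products have norm at most $e^{o(N)}$. A path that is not at $e_0$ at the middle
time spends half of its time in one contracted direction. These paths have total
weight $O(e^{-cN})$. Consequently
\[
\Pi_-=\xi\phi+O(e^{-cN})\qquad\text{and}\qquad\Pi_+=\psi\zeta+O(e^{-cN}).
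\]
Here the row $\phi$ and the column $\psi$ have norm at most $e^{o(N)}$, and, since
$\omega$ is tame,
\[
\xi=e_0+X_\infty e_++U_\infty e_*,\qquad
\zeta=(e_0+Y_\infty e_-+V_\infty e_*)^T.
\]
By construction,
\[
\zeta(I+\Gamma_0)\xi
=1+U_\infty V_\infty-(1+\alpha^2)\frac{X_\infty Y_\infty}{X_{k_0}Y_{k_0}}=0 .
\]
The other occurrences of the word are at distance at least $2N$ from $[-N,N)$. They
change each matrix by at most $\rho^{-N}$, and hence change the product by at most
$\rho^{-N}e^{o(N)}$. Thus $\|B_n^{2N}(f^{-N}\omega)\|\le e^{-c_4N}$ on $G$, with
$c_4>0$ independent of $n$.

The sets $f^{-s}G$, $0\le s<N$, are disjoint. So their union has measure at least
some $c_5>0$, independent of $n$. Fix $\vep>0$. Since $\lambda_1(A)=0$ and
$B_n\to A$, there is a block length $n_0$ such that the functions $\varphi_t$ in
\eqref{e.phi} have mean at most $\vep$ for all large $n$. Bound the product over
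$[-N,2N)$ by \eqref{e.phi}, except that on $f^{-s}G$ we use the estimate above for
the interval $[s-N,s+N)$. This gives
\[
3N\lambda_1(B_n)\le3N\vep+4\Lambda n_0-c_4c_5N .
\]
Hence $\limsup_n\lambda_1(B_n)\le-c_4c_5/3$.
\end{proof}

This proves Theorem~\ref{t.example}. By Theorem~\ref{t.gibbs}, the same cocycle $A$
is a point of continuity in the $\theta'$-H\"older norm for all small $\theta'$.

\subsection{Open problems}

The bunching exponents in Theorem~\ref{t.gibbs} are not claimed to be sharp, and
our constants depend on the unperturbed data.

\begin{problem}
Does fiber bunching imply continuity when $d=3$? For $d\ge4$, what is the infimum
of the numbers $s$ such that $\theta\chi(A)^s<1$ implies continuity? The results
above show that it is at most $d+1$, and that $s=1$ does not suffice.
\end{problem}

\begin{problem}
Can the constant in Theorem~\ref{t.finite} be chosen uniformly on compact sets of
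matrices and positive weights?
\end{problem}

\end{document}
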